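\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\A{(-\Delta)_p^s}
\def\E{\mathcal{E}}
\def\M{\mathcal{M}}
\def\R{\mathcal{R}}
\def\eps{\varepsilon}

\begin{document}
\title[Universal bounds for degenerate parabolic equations]{On universal
bounds and the Liouville property for the parabolic fractional $p$-Laplace
equation with a subcritical source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R11, 35K65, 35B53, 35B44}
\keywords{Fractional $p$-Laplace operator, parabolic Liouville theorem,
universal bounds, type I blow-up, Stroock--Varopoulos inequality.}

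\begin{abstract}
Let $0<s\le 1$, $1<p<\infty$, and let $p^\star$ be the Sobolev exponent of
$W^{s,p}(\RR^N)$. We study nonnegative, spatially bounded solutions of
$\partial_tu+\A u=u^{q-1}$, where $s=1$ corresponds to the classical
$p$-Laplacian. In the whole range $\max\{2,p\}<q<p^\star$ we prove that a
solution on $\RR^N\times(0,T)$ is bounded by $C\min\{t,T-t\}^{-1/(q-2)}$, with
$C$ independent of the solution. Hence every blow-up is of type I, and zero is
the only solution defined for all real times. The bound fails for $q=p^\star$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We ask how large a nonnegative solution of the equation
\begin{equation}\label{par}
\partial_tu+\A u=u^{q-1}\qquad\text{in }\RR^N\times I
\end{equation}
can be. Here $N\ge1$, $I$ is an open interval and $1<p<\infty$. For $0<s<1$,
\[
\A u(x)=2\,\mathrm{P.V.}\int_{\RR^N}
\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{N+sp}}\,dy;
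\]
any other normalizing constant can be removed by a dilation in $x$. For $s=1$
we put $\A u=-\operatorname{div}(|\nabla u|^{p-2}\nabla u)$. Our standing
assumption is
\begin{equation}\label{range}
\max\{2,p\}<q<p^\star,
\end{equation}
where $p^\star=Np/(N-sp)$ if $N>sp$, and $p^\star=\infty$ otherwise.

For $p=2$ and $s=1$, Gidas and Spruck \cite{GS} excluded positive stationary
solutions in this range, and Giga and Kohn \cite{GK} determined the blow-up
rate. The nonexistence of positive solutions with $I=\RR$, which yields
universal bounds \cite{PQS2}, remained a conjecture for a long time.
Bidaut-V\'eron \cite{BV} proved it in a smaller range by integral estimates,
and Quittner \cite{Q} settled it using the Giga--Kohn energy. An analogue for
the linear operator $(\partial_t-\Delta)^s$ appears in \cite{GOX}.

For $p\ne2$ we know of no substitute for the Giga--Kohn energy. When $s=1$,
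the stationary theorem is due to Serrin and Zou \cite{SZ}, while the universal
blow-up bounds for general solutions known to us require a restriction of
Fujita type on $q$; see \cite{AT}. When $s<1$, stationary supersolutions are
studied in \cite{DQ,Liu}, where the threshold is the Serrin exponent. Gal and
Warma \cite{GW} considered the parabolic Dirichlet problem with $p\ge2$. They
proved a nonlinear Stroock--Varopoulos inequality and used it to close the
$L^r$ energy estimate for $r>N(q-p)/(sp)$. They obtained local existence and
showed that blow-up can occur, but did not consider its rate.

In this paper we prove the universal bound and the Liouville theorem for
\eqref{par} in the whole range \eqref{range}. To our knowledge the result is
new for every $p\neq2$, including the case $s=1$; we claim no novelty for
$p=2$. The point of departure is that $r=q$ satisfies the condition of
\cite{GW} exactly when $q<p^\star$. Their estimate can then be localized and
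iterated, and it bounds $u$ in terms of local space-time integrals of
$u^{2q-2}$. Our main new tool controls these integrals. It is the weighted
coercivity inequality
\begin{equation}\label{intro}
\|u^{q-1}\|_{2}\le C\big(1+\|\A u-u^{q-1}\|_{2}\big),\qquad u\ge0,
\end{equation}
which we derive from the stationary Liouville theorem through a pointwise
inequality between maximal functions. Along \eqref{par}, it shows that the
dissipation dominates both the energy and the energy flux, so that no
monotonicity formula is needed.

We have no reference for the stationary theorem when $s<1$ and $p\ne2$, so we
prove the version that we need. The proof uses Brock's continuous Steiner
symmetrization \cite{Br}; see \cite{DV} for Gagliardo seminorms. The idea of
localizing a Pohozaev argument by means of the intervals that superlevel sets
cut out of lines comes from work on the Lane--Emden system \cite{OAI}, where
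the operator is linear; see also \cite{LLZ,MW}.

\noindent\textit{Outline of paper.} Section \ref{s2} fixes the notation and
states the theorems. Section \ref{s3} deals with functions of $x$ alone and
ends with \eqref{intro}. The theorems are proved in Section \ref{s4}, and
three technical lemmas in the Appendix.

\section{Outline of results}\label{s2}

\subsection{Weighted and fractional order Sobolev spaces}

Integrals in space with no indicated domain are over $\RR^N$, and
$k'=k/(k-1)$. Unless stated otherwise, $C$ depends only on $N,s,p,q$; a
subscript indicates further dependence. For $s<1$ we write
$J(a)=|a|^{p-2}a$, $Dv(x,y)=v(x)-v(y)$, $d\nu=|x-y|^{-N-sp}dx\,dy$ and
\[
\E(u,v)=\iint J(Du)\,Dv\,d\nu,\qquad
e(v)(x)=\int\frac{|Dv(x,y)|^p}{|x-y|^{N+sp}}\,dy.
\]
For $s=1$ we set $\E(u,v)=\int|\nabla u|^{p-2}\nabla u\cdot\nabla v$ and
$e(v)=|\nabla v|^p$. In both cases $[v]^p=\int e(v)$. For functions supported
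in a fixed ball and $1\le k<p^\star$, the $L^k$ norm is bounded by a multiple
of $[v]$, and this embedding is compact.

Let $\varphi(x)=c_0(1+|x|)^{-N-sp}$, normalized by $\int\varphi=1$. Its values
at points a bounded distance apart are comparable, and
\begin{equation}\label{phi}
\varphi*\varphi\le C\varphi,\qquad
|D\varphi(x,y)|\le C\min\{1,|x-y|\}\,(\varphi(x)+\varphi(y)).
\end{equation}
We reserve the notation $\|v\|_k=(\int|v|^k\varphi)^{1/k}$ for the norm of the
\emph{weighted} space $L^k_\varphi$. This space is invariant under
translations and dilations. A \emph{cutoff} is a compactly supported Lipschitz
function $\eta$ with values in $[0,1]$; it satisfies
$e(\eta)\le C_\eta\varphi$. We also use the maximal function
\[
\M f(x)=\sup_{0<\rho\le1}\int|f(x+\rho y)|\varphi(y)\,dy
\le C\sup_{0<\rho\le1}\fint_{B_\rho(x)}|f|+C(\varphi*|f|)(x).
\]
It is bounded on $L^k_\varphi$ for $1<k<\infty$, by the Hardy--Littlewood
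theorem on unit cubes, Jensen's inequality and \eqref{phi}.

Put $X=W^{s,p}_{\rm loc}(\RR^N)\cap L^p_\varphi$, so that
$e(u)\in L^1_{\rm loc}$ for $u\in X$. Given $g\in L^{q'}_{\rm loc}$, the
equation $\A u=g$ means that $\E(u,v)=\int gv$ for all compactly supported
$v\in W^{s,p}(\RR^N)$. We shall use the following regularity results. In the
first three, $u\in X$ and $\A u=g$.

\begin{enumerate}
\item[(R1)] If $g=0$ and $0<\gamma_1<s$, then
$\|u\|_{C^{\gamma_1}(B_1)}\le C_{\gamma_1}\|u\|_p$. For $s=1$ this is
classical. For $s<1$, combine the local bound of \cite{DKP} with the H\"older
estimates of \cite{BLSc} ($p\ge2$) and \cite{GL} ($p<2$).

\item[(R2)] If $s<1$, $N>sp$, and either $g$ is bounded or $g=|u|^{q-1}$, then
$u$ is continuous \cite[Theorems 2.3 and 2.4]{Co}.

\item[(R3)] If $s=1$ and $g\in L^2_{\rm loc}$, then
$V=|\nabla u|^{p-2}\nabla u$ satisfies
\[
\|V\|_{W^{1,2}(B_1)}\le C\big(\|g\|_{L^2(B_2)}+\|V\|_{L^1(B_2)}\big).
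\]
See \cite{CM}; the case $N=1$ is immediate.

\item[(R4)] For $s=1$, bounded local weak solutions of $\partial_tu+\A u=g$
with bounded $g$ satisfy interior H\"older estimates in terms of $\sup|u|$ and
$\sup|g|$. If $p>2$, then $|\nabla u|$ is locally bounded in terms of the same
quantities \cite{DB,KM}.
\end{enumerate}

\subsection{Main results}

\begin{definition}
A \emph{solution} of \eqref{par} on $I$ is a nonnegative function
\[
u\in L^\infty_{\rm loc}(I;L^\infty(\RR^N))\cap
L^p_{\rm loc}(I;W^{s,p}_{\rm loc}(\RR^N))\cap C(I;L^2_{\rm loc}(\RR^N))
\]
such that, for every $\psi\in C_c^\infty(\RR^N\times I)$,
\[
\int_I\E(u,\psi)\,dt=\int_I\int(u\,\partial_t\psi+u^{q-1}\psi)\,dx\,dt.
\]
\end{definition}

No decay, symmetry or monotonicity is required, and nothing is assumed at the
ends of $I$.

\begin{theorem}\label{main}
Let $N\ge1$, $0<s\le1$, $1<p<\infty$, and assume \eqref{range}. There is
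$C=C(N,s,p,q)$ such that every solution of \eqref{par} on $I$ satisfies
\begin{equation}\label{ub}
\|u(t)\|_{L^\infty(\RR^N)}\le
C\operatorname{dist}(t,\RR\setminus I)^{-\frac1{q-2}},\qquad t\in I.
\end{equation}
In particular:
\begin{enumerate}
\item[(a)] If $I=\RR$, then $u\equiv0$.
\item[(b)] If $I=(0,T)$, then $u(t)\le C(T-t)^{-1/(q-2)}$ for $T/2\le t<T$.
Thus every blow-up is of type I.
\item[(c)] If $I=(0,\infty)$, then $u(t)\le Ct^{-1/(q-2)}$ for all $t>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The solution $((q-2)(T-t))^{-1/(q-2)}$ shows that the power in \eqref{ub} is
exact. Assertion (a) fails for $q=p^\star<\infty$, since a multiple of a
Sobolev extremal is then a bounded stationary solution (see \cite{BMS} for
$s<1$). It also fails for $q=2$, because of $u=e^t$.
\end{remark}

For the classical $p$-Laplacian the bound localizes to arbitrary open sets,
with no boundary or growth condition.

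\begin{theorem}\label{local}
Let $s=1$, assume \eqref{range}, and let $\Omega\subset\RR^N$ be open. Every
nonnegative continuous local weak solution of $\partial_tu+\A u=u^{q-1}$ in
$\Omega\times(0,T)$ satisfies
\[
u(x,t)\le C(N,p,q)\Big(t^{-\frac1{q-2}}+(T-t)^{-\frac1{q-2}}
+\operatorname{dist}(x,\partial\Omega)^{-\frac p{q-p}}\Big).
\]
\end{theorem}

Two exponents will recur:
\[
\alpha=\frac{sp}{q-p},\qquad m=\frac2{q'}=\frac{2q-2}q.
\]
By \eqref{range}, $\alpha q>N$ and $1<m<2$. The equation is invariant under
\begin{equation}\label{scale}
u(x,t)\longmapsto\Lambda\,u(x_0+\Lambda^{1/\alpha}x,\,t_0+\Lambda^{q-2}t),
\qquad\Lambda>0.
\end{equation}

\section{Auxiliary stationary problems}\label{s3}

\subsection{The localized Stroock--Varopoulos inequality}

For $r\ge2$ let $\beta(a)=|a|^{r-2}a$ and $G(a)=|a|^{(r-2)/p}a$. The pointwise
form of the inequality of Gal and Warma \cite[Lemma 3.9 and its proof]{GW} is
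\begin{equation}\label{SV}
P(a,b):=J(a-b)(\beta(a)-\beta(b))\ge C_{r,p}|G(a)-G(b)|^p,\qquad a,b\in\RR,
\end{equation}
where $C_{r,p}=(r-1)(p/(p+r-2))^p$. Note that $r^{-p}\le C_{r,p}\le1$. We need
the following version with cutoffs, which is proved in the Appendix.

\begin{lemma}\label{lSV}
For $0<\eps<1$ there is $C_\eps$, depending only on $p$ and $\eps$, such that
\begin{multline}\label{SV1}
J(a-b)\big(\xi_1^p\beta(a)-\xi_2^p\beta(b)\big)\\
\ge(1-\eps)\max\{\xi_1,\xi_2\}^pP(a,b)
-C_\eps|\xi_1-\xi_2|^p\max\{|a|,|b|\}^{r+p-2}
\end{multline}
for $a,b\in\RR$ and $\xi_1,\xi_2\ge0$. If $\eta$ is a cutoff, $u\in X$, and
either $r=2$ or $u$ is bounded, then
\begin{equation}\label{SV2}
(1-\eps)C_{r,p}[\eta G(u)]^p\le\E(u,\eta^p\beta(u))
+C_\eps\int|u|^{r+p-2}e(\eta).
\end{equation}
\end{lemma}

Suppose that $\A u=g$ and that $\eta=1$ on $B_{R+1}$. Taking $r=2$, and
estimating directly the pairs in $B_R\times B_{R+1}^c$, we obtain
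\begin{equation}\label{cac}
\int_{B_R}e(u)+[\eta u]^p\le C_\eta\Big(\int\eta^p|gu|+\|u\|_p^p\Big).
\end{equation}

\begin{lemma}\label{cpt}
Let $u_n\in X$ and $\A u_n=g_n$, with $\|u_n\|_p+\|g_n\|_{q'}$ bounded. Along
a subsequence, $u_n\to u\in X$ in $L^q_{\rm loc}$ and a.e.,
$g_n\rightharpoonup g$ in $L^{q'}_\varphi$, and $\A u=g$.
\end{lemma}

\begin{proof}
Sobolev's inequality gives
$\int\eta^p|g_nu_n|\le C_\eta\|g_n\|_{q'}[\eta u_n]$. Hence the left side of
\eqref{cac} is bounded for each $R$, and the convergences follow. If $s<1$,
then $J(Du_n)$ is bounded in $L^{p'}(B_R\times\RR^N,\nu)$ and converges a.e.,
hence weakly. If $s=1$, testing with $\eta(u_n-u)$ and using monotonicity
gives $\nabla u_n\to\nabla u$ in $L^p_{\rm loc}$. In either case the equation
passes to the limit.
\end{proof}

Fix $\gamma\in(0,s)$. When $s<1$ we also require
\begin{equation}\label{gam}
\gamma(p-1)>sp-1,
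\end{equation}
which holds for $\gamma$ close to $s$. The next estimate is of a known type
(compare \cite{DN}), and we prove it by the compactness method of \cite{Caf}.

\begin{lemma}\label{hol}
Let $u\in X\cap L^q_\varphi$ and $\A u=g\in L^{q'}_\varphi$. Put
\[
H=\M(|u|^q)^{\frac1q}+\M(|g|^{q'})^{\frac1{q'(p-1)}}.
\]
At every Lebesgue point $x$ of $u$,
\begin{equation}\label{camp}
\fint_{B_\rho(x)}|u-u(x)|\le C\rho^\gamma H(x),\qquad0<\rho\le1.
\end{equation}
\end{lemma}

\begin{proof}
We claim that there are $\theta,\delta\in(0,1)$ such that
\begin{equation}\label{one}
\|u\|_p\le1,\quad\|g\|_{q'}\le\delta\quad\Longrightarrow\quad
\min_{c\in\RR}\|u(\theta\,\cdot)-c\|_p\le\theta^\gamma.
\end{equation}
Suppose that for some $\theta$ no $\delta$ works. By Lemma \ref{cpt}, a
sequence of counterexamples $u_n$ converges in $L^p(B_1)$ to a function $u$
with $\A u=0$ and $\|u\|_p\le1$. Apply (R1) with a fixed
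$\gamma_1\in(\gamma,s)$. Splitting the integral at $|y|=1$, we get
\[
\|u_n(\theta\,\cdot)-u(0)\|_p^p
=c_0\theta^{sp}\int\frac{|u_n(y)-u(0)|^p}{(\theta+|y|)^{N+sp}}\,dy
\le C\theta^{\gamma_1p}+C\theta^{sp}+o(1),
\]
with $C$ independent of $\theta$. For small $\theta$ this is a contradiction,
and the claim follows.

We may assume $0<H(x)<\infty$. By induction there are constants $c_k$ with
\[
\|u(x+\theta^k\cdot)-c_k\|_p\le K\theta^{k\gamma}H(x),\qquad k\ge0,
\]
provided $K=K(N,s,p,q)\ge1$ is large. Indeed, the case $k=0$ follows from
Jensen's inequality. For the inductive step apply \eqref{one} to
$(u(x+\theta^k\cdot)-c_k)/(K\theta^{k\gamma}H(x))$, whose right-hand side has
norm at most $K^{1-p}\theta^{k(sp-\gamma(p-1))}\le\delta$. It follows that
$|c_{k+1}-c_k|\le C\theta^{k\gamma}H(x)$ and $c_k\to u(x)$. Summation gives
\eqref{camp}.
\end{proof}

\subsection{Stationary solutions}

\begin{proposition}\label{ell}
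If $0\le U\in X\cap L^q_\varphi$ and $\A U=U^{q-1}$, then $U=0$.
\end{proposition}

The two lemmas below concern the case $s<1$, $N>sp$. Let
$\dot W=\{v\in L^{p^\star}(\RR^N):[v]<\infty\}$. With the norm $[\,\cdot\,]$
this is a reflexive space in which $C_c^\infty$ is dense \cite{BGV}. The first
lemma describes Brock's symmetrization followed by a stretching. Its proof is
in the Appendix.

\begin{lemma}\label{dil}
There are maps $S_\lambda$, $\lambda\ge1$, on the open subsets of $\RR$ with
the following properties.
\begin{enumerate}
\item[(a)] $S_\lambda$ preserves inclusions, $A\subset S_\lambda A$ and
$|S_\lambda A|=\lambda|A|$. Every point of $S_\lambda A$ is within distance
$(\lambda-1)|A|$ of $A$.
\item[(b)] Let $0\le w\in\dot W$ be continuous, let $\omega$ be a unit vector,
and write $x=x'+a\omega$ with $x'\perp\omega$. There is
$0\le w_\lambda\in\dot W$ with
\[
\{w_\lambda(x',\cdot)>\sigma\}=S_\lambda\{w(x',\cdot)>\sigma\}
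\quad\text{for all $x'$ and $\sigma>0$},
\]
and $[w_\lambda]\le[w^\lambda]$, where $w^\lambda(x',a)=w(x',a/\lambda)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{poh}
Let $g\ge0$ be bounded with compact support, and let $0\le w\in\dot W$ satisfy
$\A w=g$. Suppose that $g\ge w^{q-1}$ in $B_\rho$. Then, for $0<\delta<\rho$,
\[
\int_0^\infty\sigma^{q-1}
\Big(1-\frac{2|\{w\ge\sigma\}\cap B_\rho|}{|B_\delta|}\Big)_+
|\{w>\sigma\}\cap B_{\rho-\delta}|\,d\sigma\le\frac{[w]^p}{p^\star}.
\]
\end{lemma}

\begin{proof}
By (R2), $w$ is continuous. By density, the equation may be tested with any
element of $\dot W$. Fix $\omega$. Convexity and Lemma \ref{dil}(b) give
\[
\int g(w_\lambda-w)=\E(w,w_\lambda-w)\le\tfrac1p\big([w^\lambda]^p-[w]^p\big).
\]
With $\mu=\omega\cdot(x-y)/|x-y|$, a change of variables yields
\[
[w^\lambda]^p=\iint|Dw|^p\lambda^2
\big(1+(\lambda^2-1)\mu^2\big)^{-\frac{N+sp}2}d\nu.
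\]
Since $w_\lambda\ge w$, it follows that
\begin{equation}\label{up}
\limsup_{\lambda\downarrow1}\int_{B_\rho}w^{q-1}\frac{w_\lambda-w}{\lambda-1}
\le\frac1p\iint|Dw|^p\big(2-(N+sp)\mu^2\big)\,d\nu.
\end{equation}

Let $O(\sigma,\omega)$ be the set of $x\in B_{\rho-\delta}$ such that
$w(x)>\sigma$ and each of the two segments $\{x\pm t\omega:0<t<\delta\}$
contains a point where $w<\sigma$. These conditions are open in
$(x,\sigma,\omega)$. Fix $\sigma$ and $x'$. Let $A$ and $L$ be the sections of
$\{w>\sigma\}$ and $B_\rho$ over $x'$, and let $Q$ be a nonempty compact
subset of the section of $O(\sigma,\omega)$.

There are $a_1<\min Q$ and $a_2>\max Q$ in the interval $L$ at which
$w(x',\cdot)<\sigma$. Thus $A_0=A\cap(a_1,a_2)$ has compact closure in
$(a_1,a_2)$. By Lemma \ref{dil}(a), for $\lambda$ close to $1$ the set
$S_\lambda A_0\setminus A_0$ lies in $L\cap(S_\lambda A\setminus A)$ and has
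measure at least $(\lambda-1)|Q|$. On this set $w\ge\sigma-o(1)$, by
continuity. Hence
\[
\liminf_{\lambda\downarrow1}\frac1{\lambda-1}
\int_{L\cap(S_\lambda A\setminus A)}w(x',a)^{q-1}da\ge\sigma^{q-1}|Q|.
\]
Take the supremum over $Q$ and integrate in $(x',\sigma)$. By the layer cake
formula and Fatou's lemma, the left side of \eqref{up} is at least
$\int_0^\infty\sigma^{q-1}|O(\sigma,\omega)|\,d\sigma$.

Now average over $\omega$. The mean of $\mu^2$ is $1/N$, so the right side of
\eqref{up} becomes $[w]^p/p^\star$. For $x\in B_{\rho-\delta}$, the segments
$\{x+t\omega:0<t<\delta\}$ on which $w\ge\sigma$ fill a cone contained in
$\{w\ge\sigma\}\cap B_\rho$. The proportion of such directions is therefore at
most $|\{w\ge\sigma\}\cap B_\rho|/|B_\delta|$. Discarding these directions and
their opposites gives the assertion.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{ell}]
First let $N\le sp$. Picone's inequality
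$\E(v,\eta^pv^{1-p})\le[\eta]^p$ (see \cite{BF}), with $v=1+U$, gives
\[
\int U^{q-1}(1+U)^{1-p}\eta^p\le[\eta]^p
\]
for all cutoffs $\eta$. Take $\eta=1$ on $B_1$. As $R\to\infty$, the
differences (or gradients) of $\eta(\cdot/R)$ are bounded in $L^p(\nu)$ (or
$L^p$) and tend to zero pointwise, hence weakly. Mazur's lemma gives cutoffs
$\eta_n$, equal to $1$ on $B_n$, with $[\eta_n]\to0$. Thus $U=0$.

If $s=1$ and $N>p$, then $U\in C^1$ by the classical regularity theory for
subcritical equations, and the assertion is the theorem of Serrin and Zou
\cite{SZ}.

It remains to treat $s<1$, $N>sp$. Here $U$ is continuous by (R2). Let
$W=1+\|U\|_q^q$ and $0<\eps<1/2$. We write $\R$ for any quantity of the form
$C\eps W+C_\eps$. In particular $C_\eps W^\vartheta\le\R$ for any fixed
$\vartheta<1$. Choose an integer $n\ge1/\eps$ and put $\delta=1/(2n)$. By the
pigeonhole principle there is $\rho\in[1+\delta,2-\delta]$ with
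\[
\int_{B_{\rho+\delta}\setminus B_{\rho-\delta}}U^q\le C\eps W.
\]
Set $E=\int_{B_\rho}U^q\le CW$ and $g=U^{q-1}1_{B_\rho}$. Let $\eta$ be a
$\delta^{-1}$-Lipschitz cutoff, equal to $1$ on $B_\rho$ and to $0$ outside
$B_{\rho+\delta}$. From \eqref{SV2} with $r=2$ and $\|U\|_p^p\le W^{p/q}$,
\begin{equation}\label{etaU}
[\eta U]^p\le E+\R.
\end{equation}

Let $w\ge0$ minimize $\frac1p[v]^p-\int gv$ on $\dot W$. Then $\A w=g$, and we
claim that $w\le U$. By density and strict convexity, $w$ is the weak limit of
the minimizers $w_j$ among functions vanishing outside $B_j$. For
$v=(w_j-U)_+$ we have $\E(w_j,v)-\E(U,v)\le0$. The integrand of this
difference is nonnegative, and positive where $Dv\ne0$. Thus $v=0$, which
proves the claim.

Put $Z=\int g(U-w)\ge0$, so that $[w]^p=E-Z$. By \eqref{etaU},
\[
E=\E(w,\eta U)\le\tfrac1{p'}[w]^p+\tfrac1p[\eta U]^p\le E-\tfrac1{p'}Z+\R.
\]
Hence $Z\le\R$. As $w^q\ge U^q-qU^{q-1}(U-w)$, we obtain
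\begin{equation}\label{wq}
\int_{B_{\rho-\delta}}w^q\ge E-\R.
\end{equation}

Next, test the equation for $U$ with a fixed cutoff equal to $1$ on $B_2$.
H\"older's inequality and \eqref{cac} give
$\int_{B_2}U^{q-1}\le CW^{1/p'}$. Therefore
\[
2|\{w\ge\sigma\}\cap B_\rho|\le\eps|B_\delta|\qquad\text{for }
\sigma\ge\sigma_0:=(C_\eps W^{1/p'})^{\frac1{q-1}}.
\]
Since $q'<p'$, we have $\sigma_0^q=C_\eps W^{q'/p'}\le\R$. Lemma \ref{poh}
yields
\[
\frac{1-\eps}q\int_{B_{\rho-\delta}}(w^q-\sigma_0^q)_+\le\frac E{p^\star}.
\]
With \eqref{wq} this gives $(1/q-1/p^\star)E\le\R$, and so
$\int_{B_1}U^q\le\R$.

The same holds for all translates of $U$, that is,
\[
\int_{B_1(x)}U^q\le C\eps\,(\varphi*U^q)(x)+C_\eps.
\]
Multiply by $\varphi(x)$, integrate, use \eqref{phi} and fix $\eps$ small.
This gives $\|U\|_q\le C$. Applying this bound to $R^\alpha U(R\,\cdot)$, we
find $\int_{B_R}U^q\le CR^{N-\alpha q}$, which tends to zero as $R\to\infty$.
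\end{proof}

\subsection{The coercivity estimate}

\begin{lemma}\label{key}
Let $0\le u\in X\cap L^q_\varphi$ and $\A u=u^{q-1}-h$ with
$h\in L^{q'}_\varphi$. For every $\eps>0$,
\begin{equation}\label{pt}
u^q\le\eps\,\M(u^q)+C_\eps\big(\M(|h|^{q'})+1\big)
\end{equation}
at all Lebesgue points of $u$, with $C_\eps$ independent of $u$ and $h$.
\end{lemma}

\begin{proof}
Otherwise, for some $\eps$ and every $n\ge1$, there is a pair $(u_n,h_n)$
violating \eqref{pt} with $C_\eps=n$ at a Lebesgue point, which we take to be
the origin. Then $\Lambda_n=u_n(0)\ge1$, so
$\rho_n=\Lambda_n^{-1/\alpha}\le1$. The functions
$v_n=\Lambda_n^{-1}u_n(\rho_n\cdot)$ and $k_n=\Lambda_n^{1-q}h_n(\rho_n\cdot)$
satisfy $\A v_n=v_n^{q-1}-k_n$ and
\[
v_n(0)=1,\qquad\M(v_n^q)(0)\le1/\eps,\qquad\M(|k_n|^{q'})(0)\le1/n.
\]
In particular $\|v_n\|_q$ is bounded and $\|k_n\|_{q'}\to0$. By Lemma
\ref{cpt} and Fatou's lemma, a subsequence converges in $L^q_{\rm loc}$ to a
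function $U$ as in Proposition \ref{ell}. Thus $U=0$. On the other hand,
\eqref{camp} gives $\fint_{B_\rho}|v_n-1|\le C_\eps\rho^\gamma$ for all $n$
and all $\rho\le1$. Letting $n\to\infty$ and then $\rho\to0$, we reach a
contradiction.
\end{proof}

The energy flux caused by the weight will be measured by
\[
\Gamma u(x)=\frac1{\varphi(x)}\int
\frac{|Du|^{p-1}|D\varphi|}{|x-y|^{N+sp}}\,dy\quad(s<1),\qquad
\Gamma u=|\nabla u|^{p-1}\frac{|\nabla\varphi|}{\varphi}\quad(s=1).
\]

\begin{proposition}\label{coer}
Let $0\le u\in X\cap L^\infty(\RR^N)$ and $\A u=u^{q-1}-h$ with
$h\in L^2_\varphi$. Put $\mathcal D=1+\|h\|_2^2$. Then
\begin{enumerate}
\item[(a)] $\int u^{2q-2}\varphi\le C\mathcal D$;
\item[(b)] $\int(e(u)+u^q)\varphi\le C\mathcal D^{1/m}$;
\item[(c)] $\|\Gamma u\|_2^2\le\eps\mathcal D+C_\eps$ for every $\eps>0$.
\end{enumerate}
The constants do not depend on $\sup u$.
\end{proposition}

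\begin{proof}
Take the $L^m_\varphi$ norm in \eqref{pt}. Since $m>1$ and
$\|u^q\|_m<\infty$, the first term on the right is absorbed for small $\eps$.
As $qm=2q-2$ and $q'm=2$, this proves (a).

Let $g=u^{q-1}-h$ and $F=1+u^q+|g|^{q'}$. By (a) and the translates of
\eqref{cac},
\begin{equation}\label{F}
\|F\|_m^m\le C\mathcal D,\qquad\int_{B_2(x)}e(u)\le C(\varphi*F)(x).
\end{equation}
Integrating the second inequality against $\varphi$ and using
$\|F\|_1\le\|F\|_m$, we get (b).

To prove (c), first let $s<1$. The function $H$ of Lemma \ref{hol} satisfies
$H^{p-1}\le C(\M F)^{1/q'}$, so $\|H^{p-1}\|_2^2\le C\mathcal D$. Applying
\eqref{camp} on $B_{|x-y|}(x)\subset B_{2|x-y|}(y)$ gives
\[
|Du(x,y)|\le C|x-y|^\gamma(H(x)+H(y))\qquad\text{for a.e. }|x-y|\le1/2.
\]
For $\delta\le1/2$ write $\Gamma u=\Gamma_1+\Gamma_2$, where $\Gamma_1$ is the
contribution of $|x-y|<\delta$. By Minkowski's inequality and \eqref{gam},
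\[
\|\Gamma_1\|_2\le C\|H^{p-1}\|_2\int_{B_\delta}|z|^{\gamma(p-1)+1-N-sp}dz
\le C\delta^{\gamma(p-1)+1-sp}\,\mathcal D^{1/2}.
\]
For $|x-y|\ge\delta$ we have $|D\varphi||x-y|^{-N-sp}\le C_\delta k(x,y)$,
where $k(x,y)=\varphi(x-y)(\varphi(x)+\varphi(y))$. This kernel is symmetric
and $\int k(x,y)\,dy\le C\varphi(x)$. By the Cauchy--Schwarz inequality and
(a),
\[
\|\Gamma_2\|_2^2\le C_\delta\iint|Du|^{2p-2}k\,dx\,dy
\le C_\delta\int u^{2p-2}\varphi\le C_\delta\mathcal D^{\frac{p-1}{q-1}}.
\]
Choosing $\delta$ small and using Young's inequality, we obtain (c).

If $s=1$, then (R3), the compactness of $W^{1,2}(B_1)\subset L^2(B_1)$ and
\eqref{F} give, for every $\delta>0$,
\[
\int_{B_1(x)}|\nabla u|^{2p-2}\le\delta\int_{B_2(x)}g^2
+C_\delta(\varphi*F)(x)^{2/p'}.
\]
Integrate against $\varphi$. Since $2/p'<m$, we find
$\|\Gamma u\|_2^2\le C\delta\mathcal D+C_\delta\mathcal D^{q'/p'}$, and (c)
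follows again.
\end{proof}

\section{Proof of the main results}\label{s4}

\subsection{Proof of Theorem \ref{main}}

The next lemma, proved in the Appendix, is purely qualitative. It ensures that
the terms we absorb are finite.

\begin{lemma}\label{fin}
If $u$ is a solution on $I$ and $I'\Subset I$, then
\[
\int_{I'}\int\big(e(u)+(\Gamma u)^2\big)\varphi\,dx\,dt<\infty.
\]
\end{lemma}

\begin{remark}\label{test}
As usual, test functions that depend on $u$ are justified by mollification in
time. Once $e(u)\varphi$ is known to be integrable, we may also use $\varphi$
in place of a cutoff. Indeed, let $\psi$ be bounded with $e(\psi)\varphi$
integrable, and let $\eta_R=\eta(\cdot/R)$, where $\eta=1$ on $B_1$. For
$R\ge1$,
\[
|D(\eta_R\varphi\psi)|\le\varphi(x)|D\psi|
+C\sup|\psi|\min\{1,|x-y|\}(\varphi(x)+\varphi(y)).
\]
The right side is integrable against $|Du|^{p-1}d\nu\,dt$ by H\"older's
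inequality, so we may let $R\to\infty$. The case $s=1$ is the same, with
gradients.
\end{remark}

By \eqref{scale}, it is enough to show that every solution on $(-2,2)$
satisfies $\|u(0)\|_{L^\infty}\le C$. Indeed, this gives
$\Lambda\|u(t_0)\|_{L^\infty}\le C$ whenever
$2\Lambda^{q-2}\le\operatorname{dist}(t_0,\RR\setminus I)$.

\medskip
\noindent\textbf{Step 1 (Weighted energy inequality).}
Fix $\zeta\in C_c^1(-2,2)$ with $0\le\zeta\le1$, $\zeta=1$ on $[-1,1]$ and
$|\zeta'|\le C\zeta^{1/m}$; a high power of a smooth cutoff will do. Since
$m<2$, also $|\zeta'|^2\le C\zeta$. We show that
\begin{equation}\label{en}
\frac12\int\zeta\|\partial_tu\|_2^2\,dt
\le\int|\zeta'|\,\|e(u)+u^q\|_1\,dt+\int\zeta\|\Gamma u\|_2^2\,dt<\infty.
\end{equation}

We use the time regularization of Landes \cite{La}. Let
$\operatorname{supp}\zeta\subset(a,b)\Subset(-2,2)$. For $\tau>0$ put
\[
u_\tau(t)=\frac1\tau\int_a^t\exp\Big(\frac{t'-t}\tau\Big)u(t')\,dt',\qquad
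z=\partial_tu_\tau=\frac{u-u_\tau}\tau.
\]
As $\tau\to0$, the integrals of $\|u_\tau-u\|_2^2$ and $\|e(u_\tau-u)\|_1$
over $(a,b)$ tend to zero. Test the equation with $\zeta\varphi z$. Since
$u=u_\tau+\tau z$, the time derivative contributes
\[
\int\Big(\zeta-\frac\tau2\zeta'\Big)\|z\|_2^2\,dt
\ge\frac34\int\zeta\|z\|_2^2\,dt-C\int_a^b\|u-u_\tau\|_2^2\,dt.
\]
For $s<1$ we have $D(\varphi z)=\varphi(y)Dz+z(x)D\varphi$, and
$J(Du)Dz\ge J(Du_\tau)Dz$ because $J$ is increasing. Hence
\[
\E(u,\varphi z)\ge\frac1p\frac d{dt}\|e(u_\tau)\|_1-\|\Gamma u\|_2\|z\|_2.
\]
The product rule gives the same inequality for $s=1$. Consequently,
\[
\frac12\int\zeta\|z\|_2^2\,dt\le\iint\zeta u^{q-1}z\varphi\,dx\,dt
+\int|\zeta'|\,\|e(u)\|_1\,dt+\int\zeta\|\Gamma u\|_2^2\,dt+o(1).
\]
By Lemma \ref{fin} and the boundedness of $u$ on $(a,b)$, the functions
$\zeta^{1/2}z$ are bounded in $L^2((a,b);L^2_\varphi)$. Thus $\partial_tu$ is
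a function where $\zeta>0$, and
$\zeta^{1/2}z\rightharpoonup\zeta^{1/2}\partial_tu$. The first term on the
right tends to $-\frac1q\iint\zeta'u^q\varphi\,dx\,dt$, and \eqref{en}
follows.

\medskip
\noindent\textbf{Step 2 (Universal integral estimate).}
For a.e.\ $t$ with $\zeta(t)>0$, Proposition \ref{coer} applies to $u(t)$ with
$h=\partial_tu(t)$ and $\mathcal D(t)=1+\|\partial_tu(t)\|_2^2$. Inserting
parts (b) and (c) into \eqref{en}, we get
\[
\frac12\int\zeta\mathcal D\,dt\le C+C\int(\zeta\mathcal D)^{1/m}dt
+\frac14\int\zeta\mathcal D\,dt.
\]
The left side is finite and $m>1$. Young's inequality therefore gives
$\int\zeta\mathcal D\,dt\le C$. Using part (a), and applying the result to all
spatial translates of $u$, we conclude that
\begin{equation}\label{int}
\sup_{x_0\in\RR^N}\int_{-1}^1\int_{B_1(x_0)}u^{2q-2}\,dx\,dt\le C.
\end{equation}

\medskip
\noindent\textbf{Step 3 (Iteration of the $L^r$ estimate).}
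Let $v=1+u$, so that $v\ge1$ and $\partial_tv+\A v\le v^{q-1}$. Let $\eta$ be
the translate by $x_0$ of a fixed cutoff equal to $1$ on $B_1$. Testing with
$\eta^pv^{r-1}$ and using \eqref{SV2}, we get for $r\ge2$ and a.e.\
$t\in(-1,1)$
\begin{equation}\label{Lr}
\frac1r\frac d{dt}\int\eta^pv^r+\frac1{2r^p}\big[\eta v^{\frac{r+p-2}p}\big]^p
\le C\int v^{r+q-2}\varphi(\cdot-x_0),
\end{equation}
with $C$ independent of $r$. Fix $\bar p\in(q,p^\star)$ and put
$\kappa=1-p/\bar p$. By the inequalities of H\"older and Sobolev,
\begin{equation}\label{GN}
\int_{B_1(x_0)}v^{(1+\kappa)r+p-2}
\le C\Big(\int\eta^pv^r\Big)^\kappa\big[\eta v^{\frac{r+p-2}p}\big]^p.
\end{equation}
Since $q<\bar p$, the number $r_*=(q-p)/\kappa$ is smaller than $q$. Define
$r_j=r_*+(q-r_*)(1+\kappa)^j$, so that
\[
r_0=q,\qquad r_{j+1}+q-2=(1+\kappa)r_j+p-2.
\]
Let $t_j=-\frac12-2^{-j-1}$ and
\[
Y_j=\sup_{x_0}\int_{t_j}^1\int_{B_1(x_0)}v^{r_j+q-2}\,dx\,dt.
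\]
Take $r=r_j$ in \eqref{Lr}, multiply by $\min\{1,2^{j+2}(t-t_j)_+\}$ and
integrate in time. Covering $\RR^N$ by unit balls to estimate the right side,
we find
\[
\sup_{t_{j+1}<t<1}\int\eta^pv^{r_j}
+\int_{t_{j+1}}^1\big[\eta v^{\frac{r_j+p-2}p}\big]^pdt
\le C2^jr_j^pY_j\le C^{j+1}Y_j.
\]
By \eqref{GN}, $Y_{j+1}\le(C^{j+1}Y_j)^{1+\kappa}$. Hence
$Y_j^{(1+\kappa)^{-j}}\le CY_0$ for all $j$. Letting $j\to\infty$ and using
\eqref{int}, we obtain
\[
\|v\|_{L^\infty(\RR^N\times(-1/2,1))}^{\,q-r_*}\le CY_0\le C.
\]
As $u$ is continuous in time with values in $L^2_{\rm loc}$, the bound holds
at $t=0$. This proves \eqref{ub}, and with it (a)--(c). \qed

\subsection{Proof of Theorem \ref{local}}

We follow the doubling method of \cite{PQS1,PQS2}. Choose $\eps>0$ so small
that $d=|x-y|^{\eps\alpha}+|t-t'|^{\eps/(q-2)}$ is a metric on $\RR^{N+1}$. If
the theorem fails, there are solutions $u_n$ in cylinders $Q_n$ and points
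$z_n\in Q_n$ with $u_n(z_n)^\eps d(z_n,\partial Q_n)>2n$. By the doubling
lemma \cite[Lemma 5.1]{PQS1}, we may assume in addition that
$u_n^\eps\le2u_n(z_n)^\eps$ on the $d$-ball of center $z_n$ and radius
$nu_n(z_n)^{-\eps}$.

Rescale around $z_n$ by \eqref{scale} with $\Lambda=1/u_n(z_n)$. We obtain
solutions $v_n$ on the $d$-balls of radius $n$, with $v_n(0,0)=1$ and
$v_n\le2^{1/\eps}$. By (R4), a subsequence converges locally uniformly. The
gradients are bounded in $L^p_{\rm loc}$ by the energy estimate. They converge
there, as one sees by testing the difference of two equations with $v_n-v_k$
times a space-time cutoff. The limit is a nonzero bounded solution on
$I=\RR$, which contradicts Theorem \ref{main}(a). \qed

\section{Appendix}

It remains to prove Lemmas \ref{lSV}, \ref{dil} and \ref{fin}.

\begin{proof}[\bf Proof of Lemma \ref{lSV}]
By symmetry we may assume $a\ge|b|$. With $\xi=\max\{\xi_1,\xi_2\}$,
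\[
\xi_1^p\beta(a)-\xi_2^p\beta(b)\ge\xi^p(\beta(a)-\beta(b))
-p\xi^{p-1}|\xi_1-\xi_2|\,a^{r-1}.
\]
Moreover $\beta(a)-\beta(b)\ge\frac12(a-b)a^{r-2}$, and therefore
\[
(a-b)^{p-1}a^{r-1}\le(2P(a,b))^{1/p'}G(a).
\]
Young's inequality now gives \eqref{SV1}. Next,
\[
(1-\eps)|\xi_1G(a)-\xi_2G(b)|^p\le\xi^p|G(a)-G(b)|^p
+C_\eps|\xi_1-\xi_2|^pa^{r+p-2}.
\]
Combine this with \eqref{SV1}, \eqref{SV} and $C_{r,p}\le1$. Integrating
against $\nu$ and renaming $\eps$, we obtain \eqref{SV2} for $s<1$. For $s=1$
the same two uses of Young's inequality apply, starting from
\[
\beta'(u)|\nabla u|^p=C_{r,p}|\nabla G(u)|^p,\qquad
|\beta(u)||\nabla u|^{p-1}\le(\beta'(u)|\nabla u|^p)^{1/p'}|G(u)|.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{dil}]
Call a set \emph{elementary} if it is a finite union of bounded open intervals
with disjoint closures. For such a set $A$, define $T_\lambda A$ by dilating
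each component about its own center by the factor $\lambda$, up to the first
value $\lambda_1$ at which two components touch. At that value pass to the
interior of the closure, and restart with the factor $\lambda/\lambda_1$.
There are finitely many restarts.

Clearly $A\subset T_\lambda A$ and $|T_\lambda A|=\lambda|A|$. Each component
of $T_\lambda A$ meets $A$, so its points are within distance
$|T_\lambda A\setminus A|=(\lambda-1)|A|$ of $A$. Nested intervals remain
nested when both are dilated about their centers by the same factor
$\lambda\ge1$. Hence $T_\lambda$ preserves inclusions.

Let $k\ge0$ be bounded, integrable, even and nonincreasing on $[0,\infty)$.
For elementary sets $A,B$ we claim that
\begin{equation}\label{riesz}
\int_{T_\lambda A}\int_{T_\lambda B}k(a-b)\,db\,da
\ge\int_{\lambda A}\int_{\lambda B}k(a-b)\,db\,da.
\end{equation}
Consider $(\lambda/t)T_tA$ and $(\lambda/t)T_tB$ for $1\le t\le\lambda$.
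Between restarts, their components have constant lengths and centers
proportional to $1/t$. The contribution of two components is a convolution of
three symmetric nonincreasing functions, evaluated at the difference of the
centers. It is therefore nondecreasing in $t$. A restart adds only finitely
many points, and \eqref{riesz} follows.

For open $A$, let $S_\lambda A$ be the union of the sets $T_\lambda A'$ over
all elementary $A'$ with $\overline{A'}\subset A$. An increasing exhaustion
gives (a), as well as \eqref{riesz} for $S_\lambda$. If $A$ and $B$ have
finite measure, subtracting from $\lambda|A|\int k$ yields
\begin{equation}\label{per}
\int_{S_\lambda A}\int_{\RR\setminus S_\lambda B}k(a-b)\,db\,da
\le\int_{\lambda A}\int_{\RR\setminus\lambda B}k(a-b)\,db\,da.
\end{equation}
By truncation, this also holds when $k$ is singular at the origin.

Apply $S_\lambda$ to open subsets of $\RR^N$ section by section. Since the
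sets $\overline{A'}$ are compact, the result is open, and the operation
commutes with increasing unions. Hence
\[
w_\lambda(x)=\sup\big(\{0\}\cup\{\sigma>0:x\in S_\lambda\{w>\sigma\}\}\big)
\]
has the required superlevel sets, and
$\int w_\lambda^{p^\star}=\lambda\int w^{p^\star}$. Finally, for $v\ge0$,
\[
[v]^p=2p(p-1)\iint_{0<\tau<\sigma}(\sigma-\tau)^{p-2}\,
\nu\big(\{v>\sigma\}\times\{v\le\tau\}\big)\,d\tau\,d\sigma.
\]
Use \eqref{per} with $A=\{w(x',\cdot)>\sigma\}$, $B=\{w(y',\cdot)>\tau\}$ and
$k(a)=(|x'-y'|^2+a^2)^{-(N+sp)/2}$. Integration gives
$[w_\lambda]\le[w^\lambda]$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{fin}]
In this proof the constants may depend on $u$ and on the time intervals. Test
the equation with $\eta^pu$ times a cutoff in time, and use \eqref{SV2} with
$r=2$. Since $u$ is bounded, we obtain a bound for
$\int_{I'}\int_{B_1(x)}e(u)$ that is uniform in $x$. Thus $e(u)\varphi$ is
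integrable, and Remark \ref{test} applies.

If $p\le2$, H\"older's inequality gives $\Gamma u\le C(1+e(u)^{1/p'})$, which
suffices because $p'\ge2$. If $p>2$ and $s=1$, then $\Gamma u$ is bounded by
(R4).

Let $p>2$ and $s<1$. We use difference quotients as in \cite{BLSt}. Write
$\delta_hv=v(\cdot+h)-v$ for $h\in\RR^N$. Averaging over $B_{|h|}(x)$ gives
\begin{equation}\label{nik}
|\delta_hv(x)|^p\le C|h|^{sp}\big(e(v)(x)+e(v)(x+h)\big).
\end{equation}
We claim that, for $k=p,p+2,p+4,\dots$ and every $I'\Subset I$,
\begin{equation}\label{ind}
\int_{I'}\|\delta_hu\|_k^k\,dt\le C|h|^{sk},\qquad|h|\le1.
\end{equation}
The case $k=p$ follows from \eqref{nik}. Assume \eqref{ind} for some $k$, and
put $w=\delta_hu$ and $r=k-p+2$. We have $J(Du+Dw)-J(Du)=\mathfrak a\,Dw$,
where $\mathfrak a$ is symmetric in $(x,y)$ and
\[
C^{-1}|Dw|^{p-2}\le\mathfrak a\le C\big(|Du|+|Du(\cdot+h,\cdot+h)|\big)^{p-2}.
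\]
Test the equation for $w$ with $\varphi|w|^{r-2}w$ times a time cutoff that
equals $1$ on $I'$ and is supported in $I''\Subset I$. Use \eqref{SV1} with
exponent $2$ in place of $p$ and with the weights $\varphi^{1/2}$, multiply it
by $\mathfrak a$, and then apply \eqref{SV}. Since
$|\delta_h(u^{q-1})|\le C|w|$, the result is
\begin{align*}
\int_{I'}\|e(G(w))\|_1\,dt&\le C\int_{I''}\|w\|_r^r\,dt\\
&\quad+C\int_{I''}\iint\mathfrak a\,|w(x)|^r\min\{1,|x-y|^2\}
(\varphi(x)+\varphi(y))\,d\nu\,dt.
\end{align*}
The first term is at most $C|h|^{sr}$ by \eqref{ind}. So is the contribution
of $|x-y|\ge1$, because $\mathfrak a$ is bounded. For $y=x+z$ with $|z|<1$,
apply H\"older's inequality in $(x,t)$ with exponents $k/(p-2)$ and $k/r$. By
\eqref{ind}, this part is at most
\[
C|h|^{sr}\int_{B_1}|z|^{s(p-2)+2-N-sp}\,dz\le C|h|^{sr}.
\]
Since $|\delta_hw|^k\le C|\delta_hG(w)|^p$, inequality \eqref{nik} and the
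boundedness of $u$ give
\[
\int_{I'}\|\delta_h^2u\|_{k+2}^{k+2}\,dt
\le C\int_{I'}\|\delta_hw\|_k^k\,dt\le C|h|^{sp+sr}=C|h|^{s(k+2)}.
\]
As $s<1$, iterating $\delta_h=\frac12(\delta_{2h}-\delta_h^2)$ yields
\eqref{ind} for $k+2$. This proves the claim.

Now take $k\ge2p-2$. By Minkowski's inequality, the part of $\Gamma u$ coming
from $|x-y|<1$ has norm in $L^2(I';L^2_\varphi)$ at most
\[
C\int_{B_1}|z|^{s(p-1)+1-N-sp}\,dz<\infty.
\]
The remaining part is bounded, by \eqref{phi}.
\end{proof}

\end{document}
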